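\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\PMF}{\mathcal{PMF}}
\newcommand{\Lat}{\mathsf L}
\newcommand{\G}{\mathcal G}

\begin{document}

\title[Degrees of generic stretch factors]{Galois groups for random walks and degrees of generic stretch factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the stretch factor of a random mapping class of a closed surface of genus $g$ has algebraic degree $6g-6$, the largest value allowed by Thurston's bound, outside an event of exponentially small probability. Its Galois group is also as large as possible. No moment condition is needed, and the result covers punctured surfaces and walks on any infinite normal subgroup, such as the Torelli group. With probability tending to $1$, all Galois conjugates of the stretch factor are real.

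The same method gives these algebraic properties for almost all closed geodesics in moduli space.
\end{abstract}

\maketitle

\section{Introduction}

Thurston showed in \cite{Th} that the stretch factor $\lambda(f)$ of a pseudo-Anosov mapping class $f$ is an algebraic integer whose degree is at most the dimension of Teichm\"uller space. He also asserted that the bound is attained. The first proof is due to Strenner \cite{Str}, who found all the degrees that occur on a closed surface. Lanneau and Liechti \cite{LL} later attained the bound using Thurston's own construction, and inside the Torelli group.

The heuristic behind Thurston's assertion is that a polynomial with no reason to factor should be irreducible, so that the maximal degree ought to be the \emph{generic} one. (See \cite{Str,Mar} for background.) The examples above are very special mapping classes, and to the best of our knowledge it has remained open whether the heuristic is correct. We prove that it is.

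Let $S$ be a connected oriented surface of genus $g$ with $p$ punctures, and assume that $d=3g-3+p\ge 2$. Thurston's bound is $2d$. Let $W_d=(\Z/2)\wr S_d$ be the group of permutations of $2d$ objects which preserve a partition into pairs. We call a stretch factor \emph{full} if its minimal polynomial is reciprocal of degree $2d$ and has Galois group $W_d$. A subgroup of $\Mod(S)$ is \emph{almost normal} if its normalizer has finite index.

\begin{thm}\label{thm:walks}
Let $\mu$ be a probability measure on $\Mod(S)$ such that the semigroup generated by its support contains an infinite almost normal subgroup. Let $(w_n)$ be the associated random walk. Then there is $C\ge1$ such that, for all $n$,
\[
\PP\big(w_n\text{ is pseudo-Anosov and }\lambda(w_n)\text{ is full}\big)\ge 1-Ce^{-n/C}.
\]
Moreover, the probability that all Galois conjugates of $\lambda(w_n)$ are real tends to $1$.
\end{thm}

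This applies to simple random walk on $\Mod(S)$, or on a finite index subgroup, for any finite symmetric generating set. Since $\mu$ need not be finitely supported, it also applies to every term of the Johnson filtration and to point-pushing subgroups. In particular we get an existence statement.

\begin{cor}
Every infinite normal subgroup of $\Mod(S)$ contains a pseudo-Anosov element whose stretch factor is totally real of degree $6g-6+2p$.
\end{cor}

The last assertion of Theorem \ref{thm:walks} shows that two well-known obstructions apply only rarely. These are the obstruction of Hubert--Lanneau \cite{HL} to arising from Thurston's construction, and that of Shin--Strenner \cite{SS} to arising from Penner's.

Random mapping classes are pseudo-Anosov by work of Maher \cite{Mah}, Rivin \cite{Riv} and Kowalski \cite{Kow}. The last two authors show that the characteristic polynomial on $H_1(S)$ is generically irreducible. That polynomial does not see the stretch factor, because the invariant foliations are generically nonorientable: they lie in the principal stratum, by Gadre--Maher \cite{GaM}. The stretch factor is instead an eigenvalue of one linear piece of the piecewise linear action on measured foliations. The relevant piece depends on the whole sample path, so one is not dealing with a product of independent matrices.

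We get around this with an idea from the work of Sisto and Taylor on largest projections \cite{ST}. They plant a prescribed word in the sample path, flank it with buffers, and show that its effect survives the rest of the path. They also estimate probabilities by replacing a short subpath while everything else is kept fixed. For them, what survives is a subsurface projection. For us it is a matrix: buffers force the rest of the path to act linearly, and the planted words can then be resampled independently.

\subsection*{Application to closed geodesics in moduli space}
A second standard meaning of ``generic'' comes from ordering pseudo-Anosov conjugacy classes by stretch factor. Let $\G(R)$ be the set of closed orbits $\gamma$ of the Teichm\"uller flow, on the moduli space of unit area quadratic differentials, with least period $\ell(\gamma)\le R$. The stretch factor associated to $\gamma$ is $e^{\ell(\gamma)}$.

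\begin{thm}\label{thm:geodesics}
Let $S$ be closed of genus at least $2$. The proportion of $\gamma\in\G(R)$ for which $e^{\ell(\gamma)}$ is full and totally real tends to $1$ as $R\to\infty$.
\end{thm}

The closest earlier result is due to Hamenst\"adt \cite{Ham2}. She showed that a typical closed orbit in a stratum of \emph{abelian} differentials has a totally real trace field of degree $g$. Such orbits form a vanishing proportion of $\G(R)$, and their stretch factors have degree at most $2g$. We do not treat a third model, counting in balls of a Cayley graph.

\subsection*{Outline}
Section \ref{sec:statement} isolates the properties of $\Mod(S)$ that we need and states a general theorem. Section \ref{sec:resample} shows that linearly many planted words can be resampled. Sections \ref{sec:sieve} and \ref{sec:real} use this freedom to control the Galois group and the location of the eigenvalues. The geometric work is in Section \ref{sec:mcg}, where we verify the hypotheses for mapping class groups. Theorem \ref{thm:geodesics} is proved in Section \ref{sec:geodesics}.

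\section{Statement of the general theorem}\label{sec:statement}

Let $\Lat$ be a lattice in $\R^{2d}$ and let $\omega$ be a symplectic form which is integral on $\Lat$. We write $\Sp$ for the symplectic group of $\omega$, and $\Sp(\Lat)$ for the stabilizer of $\Lat$ in it.

If the characteristic polynomial of $b\in\Sp(\Lat)$ is separable, then its roots form $d$ pairs $\{z,z^{-1}\}$, so its Galois group is a subgroup of $W_d$. We call $b$ \emph{full} if the polynomial is separable and its Galois group is all of $W_d$. The polynomial is then irreducible. We call $b$ \emph{loxodromic} if its $2d$ eigenvalues have distinct moduli. They are then real.

\begin{defn}
A \emph{linear model} for a countable group $G$ is a submonoid $\Lambda\subset G$ together with a homomorphism $A\colon\Lambda\to\Sp(\Lat)$.
\end{defn}

The homomorphism need not extend to $G$. What we ask instead is that any element of $G$ can be moved into $\Lambda$ by attaching buffers.

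\begin{defn}\label{defn:ample}
Fix a linear model. A subgroup $N\le G$ is \emph{ample} if the following hold.
\begin{enumerate}
\item For every $m$ there are elements $\phi_1,\dots,\phi_m,\psi_1,\dots,\psi_m\in N$, called \emph{buffers}, such that for every $v\in G$ we have $\phi_iv\psi_j\in\Lambda$ for all but at most $4m$ pairs $(i,j)$.
\item $A(N\cap\Lambda)$ is Zariski dense in $\Sp$.
\end{enumerate}
A probability measure $\mu$ on $G$ is \emph{adapted} to $N$ if every finite subset of $N$ lies in the support of some convolution power of $\mu$.
\end{defn}

\begin{thm}\label{thm:main}
Let $(w_n)$ be the random walk of a measure adapted to an ample subgroup.
\begin{enumerate}
\item There is $C\ge1$ such that, with probability at least $1-Ce^{-n/C}$, the element $w_n$ is conjugate to some $f\in\Lambda$ with $A(f)$ full.
\item With probability tending to $1$, the element $w_n$ is conjugate to some $f\in\Lambda$ with $A(f)$ loxodromic.
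\end{enumerate}
\end{thm}

The two parts are proved at the ends of Sections \ref{sec:sieve} and \ref{sec:real}.

\section{Persistence of planted words}\label{sec:resample}

In this section $\mu$ is adapted to an ample subgroup $N$. We enlarge the probability space when convenient.

\begin{prop}\label{prop:resample}
Let $\sigma$ be a finitely supported probability measure on $N\cap\Lambda$. There is $C\ge1$ such that for every $n$ there are a $\sigma$-algebra $\mathcal F$ and an event in $\mathcal F$, of probability at least $1-Ce^{-n/C}$, on which $w_n$ is conjugate to a product
\[
u_1v_1u_2v_2\cdots u_hv_h
\]
with the following properties. The integer $h\ge n/C$ and the elements $v_i\in\Lambda$ are $\mathcal F$-measurable. Conditionally on $\mathcal F$, the $u_i$ are independent with law $\sigma$.
\end{prop}

The idea is to plant linearly many buffered words, and to give up two neighboring ones whenever the word between them is not in $\Lambda$. This never requires looking at the words that we keep. The bookkeeping is a variant of Gou\"ezel's pivoting technique \cite{Gou}; see also \cite{Choi}.

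\begin{proof}
Fix buffers for $m=4\cdot6^4$. Let $\nu$ be the law of $rul$, where the three factors are independent, $r$ is uniform among the $\psi_j$, $u$ has law $\sigma$, and $l$ is uniform among the $\phi_i$. Since $\mu$ is adapted, there are $k\ge1$, $\epsilon>0$ and a probability measure $\nu'$ with $\mu^{*k}=\epsilon\nu+(1-\epsilon)\nu'$.

Sample each block of $k$ steps from $\nu$ with probability $\epsilon$, and from $\nu'$ otherwise. This gives
\[
w_n=g_0(r_1u_1l_1)g_1\cdots(r_Mu_Ml_M)g_M,
\]
where $M$ is binomial. Outside an event of exponentially small probability we have $M\ge\max\{4,\epsilon n/2k\}$. We condition on such an $M$ and on the $g_t$. The variables $r_t,u_t,l_t$ are then independent, with the laws above.

Read the word cyclically. For distinct $s,t\in\Z/M$, let $v(s,t)$ be the product of the subword that starts with $l_s$ and ends with $r_t$. Start with all indices alive. As long as there are distinct cyclically consecutive living indices $s,t$ with $v(s,t)\notin\Lambda$, delete the first such pair, in some fixed order on pairs.

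We bound the number of deletions. For each deleted pair $(s,t)$, write an opening bracket at $s$ and a closing bracket at $t$. The cyclic intervals $[s,t]$ are nested or disjoint, so the brackets determine the deleted pairs. Hence there are at most $3^M$ possible sets of deleted pairs.

Fix one such set, with $e$ pairs, and list its intervals by increasing length. The event $\{v(s,t)\notin\Lambda\}$ depends only on variables indexed by $[s,t]$, and no earlier interval contains $s$ or $t$. Conditionally on all variables except $l_s$ and $r_t$, this event has probability at most $4/m=6^{-4}$. So the $e$ events all occur with probability at most $6^{-4e}$. Therefore
\[
\PP(\text{at least }M/4\text{ pairs are deleted})\le 3^M6^{-M}=2^{-M}.
\]

In the remaining case the set $J=\{t_1<\dots<t_h\}$ of survivors has $h\ge M/2$ elements. The element $w_n$ is conjugate to
\[
u_{t_1}v(t_1,t_2)\,u_{t_2}v(t_2,t_3)\cdots u_{t_h}v(t_h,t_1),
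\]
and each $v(t_i,t_{i+1})$ lies in $\Lambda$.

The procedure only examines products in which no living $u_t$ appears. Changing $(u_t)_{t\in J}$ therefore does not change its course. So, for each fixed set $J_0$, the event $\{J=J_0\}$ does not depend on $(u_t)_{t\in J_0}$. We take $\mathcal F$ to be generated by $M$, $J$, all the $g_t,r_t,l_t$, and the $u_t$ with $t\notin J$.
\end{proof}

\section{Large Galois groups via the second moment method}\label{sec:sieve}

\subsection{The idea}
Modulo a prime, each factor $A(u_i)$ brings the law of the product closer to uniform. The factors $A(v_i)$ only translate that law, so they cannot undo the progress, however large they are. After $h$ steps, the reductions modulo exponentially many primes are nearly uniform and nearly pairwise independent. A second moment estimate then finds a prime with any prescribed Frobenius class. This is the sieve of Lubotzky--Meiri \cite{LM}, with arbitrary matrices inserted between the steps; compare also \cite{Riv,Kow,JKZ}.

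\subsection{The proof}
We use two known results. For a square-free integer $q$ with only large prime factors, write $G_q=\Sp(\Lat/q\Lat)=\prod_{\ell\mid q}\Sp_{2d}(\F_\ell)$.

\begin{thm}[{\cite{MVW,SGV}}]\label{thm:expansion}
Suppose that a finite symmetric subset of $\Sp(\Lat)$ generates a Zariski dense subgroup. Then there is $\ell_0$ such that it generates $G_q$ for every square-free $q$ whose prime factors exceed $\ell_0$, and the resulting Cayley graphs form a family of expanders.
\end{thm}

If an element of $\Sp_{2d}(\F_\ell)$ has separable characteristic polynomial, then the action of Frobenius on the roots defines a conjugacy class in $W_d$.

\begin{thm}[{\cite[Section 4]{JKZ}}]\label{thm:density}
For each conjugacy class $\kappa$ of $W_d$, the proportion of elements of $\Sp_{2d}(\F_\ell)$ with separable characteristic polynomial and Frobenius class $\kappa$ tends to $|\kappa|/|W_d|$ as the prime $\ell$ tends to infinity.
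\end{thm}

\begin{prop}\label{prop:sieve}
Let $N$ be ample. There are a finite set $U\subset N\cap\Lambda$ and $C\ge1$ with the following property. If $u_1,\dots,u_h$ are independent and uniform in $U$, and $b_1,\dots,b_h\in\Sp(\Lat)$ are arbitrary, then
\[
X=A(u_1)b_1\cdots A(u_h)b_h
\]
is full with probability at least $1-Ce^{-h/C}$.
\end{prop}

\begin{proof}
Choose a finite set $U\subset N\cap\Lambda$ containing $1$ so that the Zariski closure of $\langle A(U)\rangle$ has maximal dimension. This dimension is positive, because finite subgroups of $\Sp(\Lat)$ have bounded order. By maximality, the identity component of the closure is normalized by $A(N\cap\Lambda)$, hence by $\Sp$. So it equals $\Sp$.

Let $q$ be as in Theorem \ref{thm:expansion}, and let $P$ be the operator that averages right translations by $A(U)$, acting on functions of mean zero on $G_q$. The positive operator $P^*P$ is an average over $A(U)^{-1}A(U)$, a set which contains $A(U)^{\pm1}$. By expansion, $\|P\|\le\rho$ for some $\rho\in(0,1)$ independent of $q$.

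Translations by the $b_i$ are unitary and fix the constants. So the law of $X$ modulo $q$ is within $\rho^h$ of the uniform law in the $\ell^2$ norm. By Cauchy--Schwarz, every $E\subset G_q$ satisfies
\[
\left|\PP(X\bmod q\in E)-\frac{|E|}{|G_q|}\right|\le|G_q|^{1/2}\rho^h\le q^{2d^2}\rho^h .
\]
Set $Q=\rho^{-h/(8d^2)}$. For $q\le Q^2$ the error is at most $\rho^{h/2}$.

Fix a conjugacy class $\kappa$ of $W_d$. Let $k$ be the number of primes in $(\ell_0,Q]$, which grows exponentially in $h$. Let $Y$ count those primes modulo which $X$ has separable characteristic polynomial and Frobenius class $\kappa$. We apply the estimate above to primes and to products of two distinct primes. Together with Theorem \ref{thm:density}, it gives $c>0$ such that for large $h$,
\[
\EE Y\ge ck,\qquad \mathrm{Var}(Y)\le k+4k^2\rho^{h/2}.
\]
Thus $\PP(Y=0)\le c^{-2}(k^{-1}+4\rho^{h/2})$, which is exponentially small.

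Suppose that $Y>0$ for every $\kappa$. Then the characteristic polynomial of $X$ is separable, and its Galois group meets every conjugacy class of $W_d$. No proper subgroup of a finite group meets every conjugacy class, so $X$ is full.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Apply Proposition \ref{prop:resample} with $\sigma$ uniform on $U$. Then condition on $\mathcal F$ and apply Proposition \ref{prop:sieve} with $b_i=A(v_i)$.
\end{proof}

\section{Real eigenvalues via proximality}\label{sec:real}

For the second part of Theorem \ref{thm:main} it is enough to resample a single planted word, provided that it ranges over a suitable large set. The argument follows Abels--Margulis--Soifer \cite{AMS}.

A linear map is \emph{proximal} if it has a unique eigenvalue of maximal modulus, counted with multiplicity. This is an open condition. We use two standard facts \cite{BQ}. A real symplectic matrix is loxodromic exactly when it is proximal in each of the fundamental representations $\pi_1,\dots,\pi_d$. Every Zariski dense semigroup of real symplectic matrices contains a loxodromic element.

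\begin{prop}\label{prop:real}
Let $\Delta\subset\Sp(\Lat)$ be a Zariski dense semigroup, let $z\in\Delta$ be loxodromic, and let $\epsilon>0$. There are $a_1,a_1',\dots,a_m,a_m'\in\Delta$ and $L_0$ with the following property. For all $L_1,\dots,L_m\ge L_0$ and all $b\in\Sp(\Lat)$, the matrix $a_iz^{L_i}a_i'b$ is loxodromic for all but at most $\epsilon m$ indices $i$.
\end{prop}

\begin{proof}
Suitably rescaled, $\pi_k(z)^L$ converges to a rank one projection $\Pi_k$. Let $D_k=(\dim\pi_k)^2$. A pair $(a,a')\in\Sp\times\Sp$ defines a linear form
\[
X\mapsto\mathrm{tr}\big(\pi_k(a)\Pi_k\pi_k(a')X\big)
\]
on the endomorphisms of $\pi_k$'s underlying space. Since $\pi_k$ is irreducible, for each $X\ne0$ this expression is a nonzero regular function of $(a,a')$.

The set $\Delta\times\Delta$ is Zariski dense in the irreducible variety $\Sp\times\Sp$. We can therefore choose the pairs $(a_i,a_i')$ one at a time so that, for each $k$, any $D_k$ of the forms are linearly independent. Take $m\ge\epsilon^{-1}\sum_kD_k$.

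By compactness there is $\delta>0$ such that, for each $k$ and each $X$ of norm $1$, fewer than $D_k$ of the forms have modulus less than $\delta$ at $X$. Take $X=\pi_k(b)/\|\pi_k(b)\|$. For every other index $i$, the operator $\pi_k(a_i)\Pi_k\pi_k(a_i')X$ has rank one, bounded norm, and trace of modulus at least $\delta$. Such operators form a compact set of proximal maps. Hence $\pi_k(a_iz^La_i'b)$ is proximal for all $L\ge L_0$, where $L_0$ does not depend on $b$. In total we have excluded at most $\sum_kD_k\le\epsilon m$ indices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
Given $\epsilon$, apply Proposition \ref{prop:real} to $\Delta=A(N\cap\Lambda)$. Choose a preimage in $N\cap\Lambda$ of each $a_iz^{L_0}a_i'$, and let $\sigma$ be the law of the preimage with uniformly random index. Apply Proposition \ref{prop:resample} and condition on $\mathcal F$ and $u_2,\dots,u_h$. The probability of failure is at most $\epsilon+Ce^{-n/C}$, where $C$ depends on $\epsilon$. Let $n\to\infty$ and then $\epsilon\to0$.
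\end{proof}

\section{Proof of Theorem \ref{thm:walks}}\label{sec:mcg}

We construct a linear model for $\Mod(S)$ which computes stretch factors, and show that infinite almost normal subgroups are ample.

\subsection{Measured foliations}
Let $\MF$ be the space of nonzero measured foliations, a manifold of dimension $2d$. Let $\PMF$ be its compact projectivization, and let $i(\cdot,\cdot)$ be the intersection number. A pair $\xi,\eta$ \emph{fills} if $i(\xi,\zeta)+i(\eta,\zeta)>0$ for all $\zeta\in\MF$. We use the following standard facts.
\begin{enumerate}
\item[(F1)] The map $q\mapsto(|\mathrm{Re}\sqrt q|,|\mathrm{Im}\sqrt q|)$ is an equivariant homeomorphism from the space of marked nonzero integrable quadratic differentials onto the open set of filling pairs. The intersection number of the pair is the area of $q$ \cite{GM}. In particular, $\Mod(S)$ acts properly on filling pairs.
\item[(F2)] A pseudo-Anosov $f$ has foliations $f^\pm$ with $f(f^\pm)=\lambda(f)^{\pm1}f^\pm$. In $\PMF$, its positive powers converge to $f^+$ uniformly on compact sets missing $f^-$. If $i(\zeta,f^+)=0$ then $\zeta$ is a multiple of $f^+$. Two pseudo-Anosovs that share one fixed point in $\PMF$ share both \cite{FLP,Iv}.
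\item[(F3)] An infinite subgroup either contains a pseudo-Anosov or has a nonempty canonical reduction system \cite{Iv}.
\end{enumerate}

Let $N$ be infinite and almost normal. Its normalizer has finite index, so it preserves no multicurve. Thus $N$ contains a pseudo-Anosov by (F3). The normalizer contains a power of every Dehn twist, so it acts minimally on $\PMF$. Hence
\begin{enumerate}
\item[(F4)] the attracting points of pseudo-Anosov elements of $N$ are dense in $\PMF$.
\end{enumerate}

\subsection{The linear model}
Take a pants decomposition $a_1,\dots,a_d$. For $j=1,\dots,d$ in turn, replace $a_j$ by a different curve $a_{d+j}$ so as to obtain another pants decomposition. Then $a_{d+j}$ meets $a_j$ and is disjoint from $a_{j+1},\dots,a_d$. So the matrix $(i(a_j,a_{d+k}))_{j,k\le d}$ is triangular with nonzero diagonal, and the symmetric matrix
\[
\Omega=\big(i(a_j,a_k)\big)_{j,k\le 2d}
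\]
is invertible.

The first and last pants decompositions have no common curve, so together they fill $S$. Put them in minimal position. Their union is connected, and its dual cell structure has one square for each crossing.

Let $x,y\in\R_+^{2d}$ be vectors with strictly positive entries. Set
\[
z_j=x_j+\sqrt{-1}\,y_j\quad(j\le d),\qquad z_k=-x_k+\sqrt{-1}\,y_k\quad(k>d).
\]
Realize each square dual to a crossing of $a_j$ and $a_k$ as the parallelogram $\{sz_j+tz_k:s,t\in[0,1]\}$, preserving orientation, with $a_j$ crossing the sides parallel to $z_j$. The gluing maps have the form $z\mapsto\pm z+c$. A complementary region with $2r$ sides gives a vertex of angle $r\pi$, and $r\ge2$ unless the region is punctured. We obtain a marked quadratic differential $q(x,y)$.

On each square its two foliations are $|x_j\,ds-x_k\,dt|$ and $|y_j\,ds+y_k\,dt|$. The first depends only on $x$ and the second only on $y$, so we call them $F(x)$ and $F^*(y)$. Adding up areas gives
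\begin{equation}\label{eq:pairing}
i\big(F(x),F^*(y)\big)=x^T\Omega y .
\end{equation}
The continuous maps $F$ and $F^*$ are therefore injective. By invariance of domain, their images $V$ and $V^*$ are open cones in $\MF$. We use the same letters for their images in $\PMF$.

\begin{lemma}\label{lem:positive}
The intersection number is positive on $\overline V\times V^*$ and on $V\times\overline{V^*}$. In particular, $\overline V\cap V^*=V\cap\overline{V^*}=\emptyset$.
\end{lemma}

\begin{proof}
Let $\eta,\eta'\in V^*$. By \eqref{eq:pairing} there is $C$ with $i(\xi,\eta')\le C\,i(\xi,\eta)$ for all $\xi\in V$, hence for all $\xi\in\overline V$. So if $i(\xi,\eta)=0$, then $\xi$ has zero intersection with the whole open set $V^*$. This contradicts (F2) and (F4). The other case is symmetric.
\end{proof}

Define the monoid
\[
\Lambda=\{f\in\Mod(S): fV\subset V\text{ and }f^{-1}V^*\subset V^*\}.
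\]
The two inclusions together force $f$ to act linearly. Let $e_1,\dots,e_{2d}$ be the standard basis.

\begin{lemma}\label{lem:linear}
For each $f\in\Lambda$ there are nonnegative rational matrices $A(f)$ and $A^*(f)$, with the same characteristic polynomial, such that
\[
fF(x)=F(A(f)x),\qquad f^{-1}F^*(y)=F^*(A^*(f)y).
\]
The pair $(\Lambda,A)$ is a linear model for a suitable lattice $\Lat$ and a form $\omega$ with $\omega(e_j,e_k)=\pm2\Omega_{jk}$. Only finitely many $f\in\Lambda$ have $A(f)=I$.
\end{lemma}

\begin{proof}
Write $fF(x)=F(\alpha(x))$ and $f^{-1}F^*(y)=F^*(\beta(y))$. Intersection numbers are invariant, so
\[
\alpha(x)^T\Omega y=x^T\Omega\beta(y).
\]
Since $\Omega$ is invertible, $\alpha$ and $\beta$ are restrictions of linear maps $A=A(f)$ and $A^*=A^*(f)$, with $A^T\Omega=\Omega A^*$. They preserve the positive cone, so they are nonnegative. Clearly $f\mapsto A(f)$ is a homomorphism. By (F1),
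\begin{equation}\label{eq:iso}
f\cdot q(x,A^*y)=q(Ax,y).
\end{equation}
In particular, if $A=I$ then $f$ lies in the finite stabilizer of $q(x,y)$.

Let $\widehat S$ be the closed branched double cover on which $\sqrt{q(x,y)}$ is defined. It is built from two copies of each square and does not depend on $(x,y)$. Let $\iota(x)\in H^1(\widehat S;\R)$ be the class of $\mathrm{Re}\sqrt{q(x,y)}$. The map $\iota$ is linear and takes $\Z^{2d}$ to integral classes. Integrating over the squares, the cup product pulls back to
\[
\omega(x,x')=-2\sum_{j\le d<k}\Omega_{jk}(x_jx'_k-x_kx'_j).
\]
This form is nondegenerate. So $\iota$ is injective, and $\Lat=\iota^{-1}H^1(\widehat S;\Z)$ is a lattice containing $\Z^{2d}$.

Fix $y$. For each $x\in\R^{2d}_+$, the isomorphism \eqref{eq:iso} lifts to an orientation-preserving homeomorphism of $\widehat S$ that matches the square roots. Thus there is an automorphism $B_x$ of $H^1(\widehat S;\Z)$, preserving the cup product, with $B_x\iota(x)=\iota(Ax)$. There are only countably many such automorphisms. So a single one works for a set of $x$ of positive measure, and hence for all $x$ by linearity. It follows that $A\in\Sp(\Lat)$. In particular $A$ and $A^*$ are rational.
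\end{proof}

\begin{lemma}\label{lem:stretch}
Let $f\in\Lambda$.
\begin{enumerate}
\item If $f$ is pseudo-Anosov, then $\lambda(f)$ is the spectral radius of $A(f)$, and it is an eigenvalue.
\item Suppose that $A(f)$ is full, or that $A(f)$ and $A^*(f)$ have positive entries. Then $f$ is pseudo-Anosov, and $f^+\in V$ and $f^-\in V^*$ are given by the Perron eigenvectors of $A(f)$ and $A^*(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Choose $x,y$ so that $F(x)$ and $F^*(y)$ are not multiples of $f^\pm$. The numbers $i(f^nF(x),F^*(y))$ have exponential growth rate $\lambda(f)$. By \eqref{eq:pairing} they are comparable to $\|A(f)^n\|$. Finally, the spectral radius of a nonnegative matrix is an eigenvalue.

(2) In both cases the two matrices are irreducible in the sense of Perron--Frobenius. Indeed, an invariant coordinate subspace would give a rational factor of the characteristic polynomial. So they have positive eigenvectors $x,y$ for their common spectral radius $\lambda$.

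We have $\lambda\ge1$ since the determinant is $1$. Equality is impossible: in the first case $\lambda$ is irrational, and in the second it strictly dominates the other eigenvalues. Thus $f$ scales the transverse foliations $F(x)$ and $F^*(y)$ by $\lambda>1$ and $\lambda^{-1}$.
\end{proof}

The monoid $\Lambda$ contains the generators of Penner's construction \cite{Pen}. We recall his computation in our coordinates.

\begin{lemma}\label{lem:twists}
For each $j$, a left or right Dehn twist $t_j$ about $a_j$ lies in $\Lambda$, and
\[
A(t_j)x=A^*(t_j)x=x+(\Omega x)_je_j.
\]
Any positive powers of $A(t_1),\dots,A(t_{2d})$ generate a Zariski dense subgroup of $\Sp$.
\end{lemma}

\begin{proof}
The parallelograms crossed by $a_j$ form an annulus. It develops to the region between two broken lines which differ by the translation $z_j$ and are invariant under the translation $c_j=\sum_k\Omega_{jk}z_k$.

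Assume that $y_j>(\Omega y)_j$. Replacing $z_j$ by $z_j-c_j$ gives the same annulus with the same boundary gluings, and changes the marking by a twist $t_j$ about $a_j$. In coordinates,
\[
t_j\cdot q(x,y)=q\big(x+(\Omega x)_je_j,\ y-(\Omega y)_je_j\big).
\]
Since $\Omega_{jj}=0$, every positive vector has the form $y-(\Omega y)_je_j$ for such a $y$. This proves the first assertion.

The matrix $A(t_j)$ is a nontrivial symplectic transvection in the direction $e_j$. Identify the Lie algebra of $\Sp$ with $\mathrm{Sym}^2\R^{2d}$, with the Poisson bracket of $\omega$. The Lie algebra of the Zariski closure in question contains each $e_j^2$.

The intersection graph of the curves is connected. If $j_0,\dots,j_r$ is a geodesic in this graph, with $r\ge1$, then $[e_{j_0}e_{j_{r-1}},e_{j_r}^2]$ is a nonzero multiple of $e_{j_0}e_{j_r}$. By induction on $r$, the Lie algebra contains every monomial $e_je_k$.
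\end{proof}

\subsection{Buffers}
From now on $N$ is an infinite almost normal subgroup. The next lemma plays the role that the Behrstock inequality plays in \cite{ST}: whatever the intervening word is, it can cancel only a few of the buffers.

\begin{lemma}\label{lem:buffers}
The subgroup $N$ satisfies Definition \ref{defn:ample}(1).
\end{lemma}

\begin{proof}
By (F4), choose pseudo-Anosovs $\phi_1,\dots,\phi_m\in N$ with distinct attracting points in $V$, and $\psi_1,\dots,\psi_m\in N$ with distinct repelling points in $V^*$. By (F2), the points $\phi_i^-$ are distinct, and so are the points $\psi_j^+$. We claim that the $L$th powers of these elements are buffers when $L$ is large.

If not, there are elements $v_L$, for a sequence $L\to\infty$, and a fixed set $P$ of more than $4m$ pairs, such that $\phi_i^Lv_L\psi_j^L\notin\Lambda$ for all $(i,j)\in P$. We pass to subsequences freely. For each $(i,j)\in P$ we first find $\zeta_L\in\PMF$ with
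\begin{equation}\label{eq:related}
\zeta_L\to\psi_j^+\qquad\text{and}\qquad v_L\zeta_L\to\phi_i^-.
\end{equation}

Suppose that $\phi_i^Lv_L\psi_j^L$ sends some $\xi_L\in V$ outside $V$. Put $\zeta_L=\psi_j^L\xi_L$. By Lemma \ref{lem:positive} we have $\psi_j^-\notin\overline V$, so $\zeta_L\to\psi_j^+$. Since $\phi_i^L(v_L\zeta_L)$ stays outside the neighborhood $V$ of $\phi_i^+$, we also have $v_L\zeta_L\to\phi_i^-$. Otherwise the inverse element sends some $\eta_L\in V^*$ outside $V^*$, and the same reasoning applies to $\zeta_L=v_L^{-1}\phi_i^{-L}\eta_L$.

As $|P|>4m$, there are three pairs in $P$ with distinct first entries and distinct second entries. Lift the corresponding sequences to $\MF$ so that, for $r=1,2,3$,
\[
\zeta_L^r\to\zeta^r,\qquad v_L\zeta_L^r=c_L^r\eta_L^r,\qquad\eta_L^r\to\eta^r,
\]
with scalars $c^r_L>0$. For $r\ne s$, both $(\zeta^r,\zeta^s)$ and $(\eta^r,\eta^s)$ fill, by (F2). Invariance of intersection numbers gives
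\[
c_L^rc_L^s\to\frac{i(\zeta^r,\zeta^s)}{i(\eta^r,\eta^s)}\in(0,\infty).
\]
This holds for all three products, so each $c_L^r$ converges to a positive number.

Thus $v_L$ takes a convergent sequence of filling pairs to a convergent sequence of filling pairs. By properness we may assume that $v_L=v$ is constant. Now \eqref{eq:related} says that $v\psi_j^+=\phi_i^-$ in $\PMF$ for every $(i,j)\in P$. So $j$ determines $i$, and $|P|\le m$, a contradiction.
\end{proof}

\subsection{Zariski density}
For $N=\Mod(S)$, density follows from Lemma \ref{lem:twists}. It is analogous to the density of Rauzy--Veech groups proved in \cite{BDGGS}. The buffers let us pass to normal subgroups, even though $\Lambda$ is not closed under conjugation.

\begin{lemma}\label{lem:dense}
The subgroup $N$ satisfies Definition \ref{defn:ample}(2).
\end{lemma}

\begin{proof}
The Zariski closure $H$ of the monoid $A(N\cap\Lambda)$ is a group. Fix buffers in $N$ with $m=5$. Every element of $\Mod(S)$ is then moved into $\Lambda$ by some pair of buffers. Applying this to the elements of $N$ shows that $N\cap\Lambda$ is infinite. By Lemma \ref{lem:linear}, $H$ therefore contains a nonnegative matrix other than $I$, so $H$ is not central.

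Let $t$ be a positive power of some $t_j$ which normalizes $N$. Choose buffers $\phi,\psi$ with $v=\phi t^{-1}\psi\in\Lambda$. For each $f\in N\cap\Lambda$, both $tv$ and $tfv$ lie in $N\cap\Lambda$. Hence
\[
A(t)A(f)A(t)^{-1}=A(tfv)A(tv)^{-1}\in H .
\]
So $A(t)HA(t)^{-1}\subset H$, and equality holds because $H$ is algebraic. By Lemma \ref{lem:twists}, $H$ is normal in $\Sp$. Since it is not central, it equals $\Sp$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:walks}]
Let $N_0$ be an infinite almost normal subgroup in the semigroup generated by the support of $\mu$. Choose $D\ge1$ with $\mu^{*D}(1)>0$, and let $N$ be generated by the $D$th powers of the elements of $N_0$. It is almost normal and contains a pseudo-Anosov, so it is ample by Lemmas \ref{lem:buffers} and \ref{lem:dense}.

Each element of $N$ lies in the support of $\mu^{*Dj}$ for some $j$, and then for all larger $j$. So $\mu$ is adapted to $N$. The theorem now follows from Theorem \ref{thm:main} and Lemma \ref{lem:stretch}.
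\end{proof}

\section{Stretch factors of typical closed geodesics}\label{sec:geodesics}

In this section $S$ is closed, so $2d=6g-6$. Let $\mathfrak m$ be the Masur--Veech probability measure, which is ergodic for the Teichm\"uller flow. We write $\asymp$ for equality up to a bounded positive factor.

\begin{thm}[{\cite{EM,Ham1,ABEM}}]\label{thm:counting}
As $R\to\infty$, the following hold.
\begin{enumerate}
\item $|\G(R)|\asymp e^{2dR}/R$.
\item The sum of the length measures on the orbits in $\G(R)$, normalized to have mass $1$, converges weakly to $\mathfrak m$.
\item The number of mapping classes that move a given point of Teichm\"uller space by at most $R$ is $O(e^{2dR})$.
\end{enumerate}
\end{thm}

We record a consequence. For any nonempty open set $O$, all but $o(|\G(R)|)$ orbits in $\G(R)$ have length at least $R/2$ and spend at least a proportion $\mathfrak m(O)/2$ of their time in $O$. The first claim follows from (1). If the second failed, the offending orbits would have a weak limit which is an invariant probability measure, is bounded by a multiple of $\mathfrak m$, and gives $O$ mass at most $\mathfrak m(O)/2$. This contradicts ergodicity.

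The plan is again to plant a word $u$ and resample it. We first show that a visit to a certain open set $B_u$ is an occurrence of $u$, and we estimate the measure of that set.

\subsection*{Occurrences of a word}
We identify $V$ and $V^*$ with $\R_+^{2d}$. For $f\in\Lambda$, let $\|f\|$ be the sum of the entries of $A(f)$. By Lemma \ref{lem:twists}, some power $\theta$ of $t_1\cdots t_{2d}$ has $A(\theta)$ and $A^*(\theta)$ positive. Let $\Lambda_0=\theta\Lambda\theta$.

For $v\in\Lambda_0$, the entries of $A(v)$ are all comparable, with a uniform constant, and so are those of $A^*(v)$. By Lemma \ref{lem:stretch}, $v$ is pseudo-Anosov with $\lambda(v)\asymp\|v\|$, and its axis meets a fixed compact subset of Teichm\"uller space. Using Theorem \ref{thm:counting}(3), we get
\begin{equation}\label{eq:count}
\lambda(uv)\asymp\|uv\|\asymp\|u\|\|v\|\quad(u,v\in\Lambda_0),\qquad
\#\{v\in\Lambda_0:\|v\|\le T\}=O(T^{2d}).
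\end{equation}

By (F2) and compactness of $\PMF$, we can choose open balls $D^+$ about $\theta^+$ and $D^-$ about $\theta^-$, with compact closures in $V$ and $V^*$, so that:
\begin{itemize}
\item every foliation having zero intersection with a point of $\overline{D^+}$ lies in $\theta V$;
\item every foliation having zero intersection with a point of $\overline{D^-}$ lies in $\theta^{-1}V^*$.
\end{itemize}
In particular, $\overline{D^+}\subset\theta V$ and $\overline{D^-}\subset\theta^{-1}V^*$. For $u\in\Lambda_0$, consider the open set of marked unit area differentials
\[
B_u=\{q(x,y):x\in\R_+\,uD^+,\ y\in D^-,\ x^T\Omega y=1\},
\]
and let $O_u$ be its image in moduli space.

\begin{lemma}\label{lem:box}
There is $c>0$ such that the following hold for every $u\in\Lambda_0$.
\begin{enumerate}
\item $\mathfrak m(O_u)\ge c\|u\|^{-2d}$.
\item Let $f$ be pseudo-Anosov with $f^+\in\R_+uD^+$ and $f^-\in\R_+D^-$. If $\lambda(f)$ is large enough in terms of $u$, then $u^{-1}f\in\Lambda_0$.
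\end{enumerate}
\end{lemma}

\begin{proof}
(1) The differentials $q(x,y)$ form an open set and have the same cone angles. So they lie in the principal stratum, and period coordinates are linear in $(x,y)$. Up to a constant, the Masur--Veech measure of $B_u$ is thus the Lebesgue measure of $\{(sx,sy):q(x,y)\in B_u,\ 0<s\le1\}$.

By Fubini's theorem and homogeneity, this is at least a constant times the volume of $\{x\in\R_+uD^+:|x|\le1\}$. That set contains $c'\|u\|^{-1}A(u)D^+$ for a fixed $c'>0$, and $\det A(u)=1$. So $B_u$ has measure at least a constant times $\|u\|^{-2d}$. Finally, all the $B_u$ lie in one compact set, on which the projection to moduli space has bounded multiplicity.

(2) Let $f_n$ be a sequence of such elements with $\lambda_n=\lambda(f_n)\to\infty$. Scale so that $f_n^+=ux_n$ and $f_n^-=y_n$ with $x_n\in D^+$ and $y_n\in D^-$, and put $v_n=u^{-1}f_n$. Let $\zeta_n\in\theta^{-1}V$ be scaled to lie in a compact subset of $\MF$. Then
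\[
i(v_n\zeta_n,x_n)=\lambda_n^{-1}i(\zeta_n,ux_n)\to0,\qquad
i(v_n\zeta_n,u^{-1}y_n)=\lambda_n\,i(\zeta_n,y_n)\to\infty .
\]
The second limit uses Lemma \ref{lem:positive}, applied to $\theta\zeta_n$ and $\theta y_n$.

It follows that every projective limit of $v_n\zeta_n$ has zero intersection with a point of $\overline{D^+}$, and so lies in the open set $\theta V$. Thus $v_n\theta^{-1}V\subset\theta V$ for large $n$. Similarly, for $\zeta_n\in\theta V^*$ scaled in the same way,
\[
i(v_n^{-1}\zeta_n,y_n)=\lambda_n^{-1}i(u\zeta_n,y_n)\to0,\qquad
i(v_n^{-1}\zeta_n,ux_n)=\lambda_n\,i(\zeta_n,x_n)\to\infty .
\]
So $v_n^{-1}\theta V^*\subset\theta^{-1}V^*$ for large $n$. The two inclusions say that $\theta^{-1}v_n\theta^{-1}\in\Lambda$.
\end{proof}

Resampling should change the length of a closed geodesic by only a bounded amount. The next lemma arranges this.

\begin{lemma}\label{lem:alphabet}
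Let $E\subset\Sp(\Lat)$ be either the set of matrices that are not full, or the set of those that are not loxodromic. There is $C_0$ such that, for every $\epsilon>0$, there are $T>0$ and a finitely supported probability measure $\sigma$ on $\{u\in\Lambda_0:T\le\|u\|\le C_0T\}$ with
\[
\sigma\{u:A(u)b\in E\}\le\epsilon\qquad\text{for all }b\in\Sp(\Lat).
\]
\end{lemma}

\begin{proof}
In the first case take $u=\theta u_1\cdots u_h\theta$, with the $u_i$ as in Proposition \ref{prop:sieve} for $N=\Mod(S)$. The matrix $A(u)b$ is conjugate to $A(u_1)\cdots A(u_h)\cdot A(\theta)bA(\theta)$, so it lies in $E$ with probability at most $Ce^{-h/C}$.

The number $\log\|u\|$ ranges over an interval of length $O(h)$. Hence it lies in some interval of length $1$ with probability at least a constant times $1/h$. Let $\sigma$ be the law of $u$ conditioned on this event. Then $\sigma\{u:A(u)b\in E\}=O(he^{-h/C})$, and we take $h$ large.

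In the second case apply Proposition \ref{prop:real} to the Zariski dense semigroup $A(\Lambda_0)$, with a fixed loxodromic $z$. By \eqref{eq:count}, the norm of $a_iz^La_i'$ tends to infinity with $L$, and changes by a factor bounded in terms of $z$ when $L$ increases by $1$. So, for $T$ large, we can choose the $L_i\ge L_0$ to put all these norms in $[T,C_0T]$. Let $\sigma$ be the law of a preimage in $\Lambda_0$ of $a_iz^{L_i}a_i'$, for $i$ uniform.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:geodesics}}
Fix one of the two sets $E$. Call a closed orbit $\gamma$ \emph{exceptional} if $e^{\ell(\gamma)}$ is not full, in the first case, or not totally real, in the second. Fix $\epsilon>0$, and take $\sigma$ and $T$ from Lemma \ref{lem:alphabet}. The constants $c_i$ and $C_i$ below do not depend on $\epsilon$ or $R$.

\smallskip
\textbf{Step 1:} Almost every orbit contains many occurrences of each word in the support of $\sigma$.

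Let $\mathcal X(R)$ be the set of exceptional $\gamma\in\G(R)$ which have length at least $R/2$ and, for each $u$ in the support of $\sigma$, spend at least a proportion $\mathfrak m(O_u)/2$ of their time in $O_u$. The support is finite, so only $o(|\G(R)|)$ exceptional orbits are left out.

Every flow line spends a uniformly bounded time in $B_u$, because the flow rescales $y$ and $\overline{D^-}$ is compact. By Lemma \ref{lem:box}(1), each $\gamma\in\mathcal X(R)$ therefore has at least $c_1RT^{-2d}$ distinct lifts meeting $B_u$.

\smallskip
\textbf{Step 2:} Each occurrence gives a factorization.

A lift through $q(x,y)\in B_u$ is invariant under a pseudo-Anosov $f$ with $f^+=x$, $f^-=y$ and $\lambda(f)=e^{\ell(\gamma)}$. Distinct flow lines give distinct elements $f$. For large $R$, Lemma \ref{lem:box}(2) and \eqref{eq:count} give $f=uv$, where $v$ lies in
\[
\mathcal V(R)=\{v\in\Lambda_0:\|v\|\le C_1e^R/T\}.
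\]
Since $\gamma$ is exceptional, Lemma \ref{lem:stretch}(1) shows that $A(u)A(v)\in E$. Thus, for every $u$ in the support of $\sigma$,
\[
c_1RT^{-2d}\,|\mathcal X(R)|\le\#\{v\in\mathcal V(R):A(u)A(v)\in E\}.
\]

\smallskip
\textbf{Step 3:} Resample $u$, keeping $v$ fixed.

Average the last inequality with respect to $\sigma$. By Lemma \ref{lem:alphabet} and \eqref{eq:count},
\[
c_1RT^{-2d}\,|\mathcal X(R)|\le\epsilon\,|\mathcal V(R)|\le C_2\,\epsilon\,e^{2dR}T^{-2d}.
\]
The powers of $T$ cancel. By Theorem \ref{thm:counting}(1), we get $|\mathcal X(R)|\le C_3\epsilon|\G(R)|$ for all large $R$. Since $\epsilon$ is arbitrary, the exceptional orbits have density zero for both choices of $E$. \qed

\end{document}
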